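\documentclass[a4paper,10pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}

\allowdisplaybreaks

\begin{document}

\title{On the quadratic Hilbert--Kamke problem with six primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the equations $p_1+\dots+p_6=N_1$ and $p_1^2+\dots+p_6^2=N_2$ have a common solution in primes whenever $N_1$ is large and even, $N_2\equiv 6 \pmod{24}$, and $N_2/N_1^2$ lies in a fixed compact subset of $(1/6,1)$. Our lower bound for the number of solutions is within a power of $\log N_1$ of the expected order. The classical theorem of Hua requires seven primes.
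\end{abstract}

\section{Introduction}

The Hilbert--Kamke problem asks for solutions of the system
\begin{equation}\label{eq_HK}
x_1^j+\dots+x_s^j=N_j \qquad (1\le j\le n)
\end{equation}
in natural numbers. The quadratic case $n=2$ goes back to Cauchy, who used it with $s=4$ in his proof of the polygonal number theorem, and it was studied in detail by Kloosterman \cite{kloosterman}. For general $n$ we refer to Arkhipov \cite{arkhipov}.

The corresponding problem in primes was treated by Mardzhanishvili \cite{mardzhanishvili} and Hua \cite[Chapters X and XI]{hua}. When $n=2$, Hua obtained an asymptotic formula for the number of prime solutions for every $s\ge7$. As far as we know, no smaller number of primes has been shown to suffice for all admissible pairs $(N_1,N_2)$.

There is a simple reason why the circle method stops at seven. For six primes of size $X$, counted with logarithmic weights, the expected main term has order $X^3$. On the other hand the diagonal solutions give
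\begin{displaymath}
\int_0^1\!\!\int_0^1\Big|\sum_{p\le X}(\log p)\,e(\alpha p+\beta p^2)\Big|^6d\alpha\,d\beta\gg X^3(\log X)^3 .
\end{displaymath}
Thus the minor arcs cannot be estimated in absolute value. For integer variables Wooley \cite{wooley} has reached the critical value $s=n(n+1)$ in (\ref{eq_HK}) by translating the variables, but primality does not survive translation. The results of Zhao \cite{zhao} and Green \cite{green8} on non-diagonal quadratic equations in primes do not apply either, since they need nine and eight variables respectively.

In this paper we settle the solubility of the system
\begin{equation}\label{eq_system}
x_1+\dots+x_6=N_1,\qquad x_1^2+\dots+x_6^2=N_2
\end{equation}
in primes. If it has a solution in primes greater than $3$, then
\begin{equation}\label{eq_congruence}
N_1\equiv0\Mod 2,\qquad N_2\equiv 6\Mod{24}
\end{equation}
and $N_1^2/6\le N_2<N_1^2$. We prove that these conditions are sufficient away from the ends of the interval.

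\begin{Theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\delta>0$, and let $N_1,N_2$ be natural numbers satisfying (\ref{eq_congruence}) and
\begin{equation}\label{eq_real}
\Big(\frac16+\delta\Big)N_1^2\le N_2\le(1-\delta)N_1^2 .
\end{equation}
If $N_1$ is sufficiently large in terms of $\delta$, then (\ref{eq_system}) has at least $N_1^3(\log N_1)^{-C}$ solutions in distinct primes $x_1,\dots,x_6$.
\end{Theorem}

The Hardy--Littlewood heuristic predicts that the true order of magnitude is $N_1^3(\log N_1)^{-6}$.

The proof is a transference argument in the tradition of Green \cite{green} and Green and Tao \cite{green-tao}: the primes are replaced by a model for which the solutions can be counted. The device that makes the replacement possible is due to Ding, Li, Liu, Sun and Zhao \cite[Theorem 1.2 and Section 1.3]{ding}, and theirs is the closest earlier work in method. In their second proof that large even integers are sums of eight cubes of primes, they average the prime weights over many sublattices on which a binary quadratic form takes the same values, and they bound the mean square of the error by a Gowers norm. We apply this idea to similarities of a triple of variables, chosen so that both equations in (\ref{eq_system}) are respected. We then sum over many indices of the sublattices, which reduces the loss to a power of the logarithm. Our main input about the primes is Leng's bound \cite{leng} for the $U^3$-norm.

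\section{Outline}

Write a solution of (\ref{eq_system}) as a pair of triples. To a triple $u\in\Z^3$ we attach its sum $s(u)$ and the Eisenstein integer $z(u)=u_1+\omega u_2+\omega^2u_3$, where $\omega=e(1/3)$. The triple enters (\ref{eq_system}) only through $s(u)$ and $|z(u)|^2$.

Let $H$ be a product of $k$ distinct primes congruent to $1$ modulo $3$. Up to units there are $2^k$ Eisenstein integers $\gamma$ of norm $H$. If one of them divides $z(u)$, then we may exchange it for any other and we still have a solution. On such solutions the weight of the first triple can therefore be replaced by an average of $2^k$ weights, while the second triple is left untouched.

In Section \ref{section_transference} we apply the Cauchy--Schwarz inequality to this average. The diagonal terms save a factor $2^{k}$. Each of the other terms involves six linear forms in three free variables and is controlled by the $U^3$-norm. With $k$ a large multiple of $\log\log N_1$, the saving exceeds all the logarithmic losses. The result is a transference lemma (Lemma \ref{lemma_transference}), which says that two weights that are very close in $U^3$ give almost the same count of these special solutions.

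In Section \ref{section_proof} we deduce Theorem \ref{main} from the transference lemma, Leng's theorem and a lower bound for the model. That lower bound occupies the rest of the paper. In Section \ref{section_classes} we count the integer solutions of (\ref{eq_system}) in residue classes. In Section \ref{section_local} we estimate the local densities, and in Section \ref{section_model} we apply a sieve.

\medskip
\noindent\textbf{Remark 1.} We use coprime indices $H$ and $H'$ for the two triples. If a prime $p$ divided both, then $6N_2-N_1^2$ would have to be a square modulo $p$, and we would need many very small primes with this property. Coprime indices create no such obstruction.

\medskip
\noindent\textbf{Remark 2.} We do not obtain an asymptotic formula. We only count solutions for which the two norms $|z|^2$ have unusually many prime factors, and these form a small proportion of all solutions.

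\medskip
\noindent\textbf{Remark 3.} The problem remains open for five primes. If two of five variables are removed by the Cauchy--Schwarz inequality, then the other three are confined to a set of density about $1/N_1$. The $U^3$-norm gives no information on such a set.

\section{Notation}

Throughout, $N_1$ and $N_2$ satisfy (\ref{eq_congruence}) and (\ref{eq_real}), and we put
\begin{displaymath}
X=N_1,\qquad L=\log X,\qquad [X]=\{1,\dots,X\}.
\end{displaymath}
We assume that $X$ is large in terms of $\delta$. Implied constants may depend on $\delta$ and on an arbitrarily small $\epsilon>0$, whose value may change from line to line. The letter $p$ denotes a prime, $\tau$ is the divisor function, $\phi$ is Euler's function, and $e(t)=e^{2\pi it}$. The symbol $\E$ denotes an average, and $\sum^*_{a \bmod r}$ is a sum over reduced residue classes. Functions on $[X]$ are extended by zero to $\Z$.

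For $f:\Z/P\Z\to\C$ the Gowers norm is defined by
\begin{displaymath}
\|f\|_{U^3(\Z/P\Z)}^8=\E_{x\in\Z/P\Z}\ \E_{h\in(\Z/P\Z)^3}\ \prod_{\sigma\in\{0,1\}^3}\mathcal C^{\sigma_1+\sigma_2+\sigma_3}f(x+\sigma\cdot h),
\end{displaymath}
where $\mathcal C$ is complex conjugation. For $f:[X]\to\C$ we put
\begin{displaymath}
\|f\|_{U^3[X]}=\|f\|_{U^3(\Z/P\Z)}\big/\|1_{[X]}\|_{U^3(\Z/P\Z)}
\end{displaymath}
with any $P>8X$. This does not depend on $P$, and it is unchanged when $f(n)$ is multiplied by $e(\theta n)$ with $\theta\in\R$.

\section{Transference}\label{section_transference}

\subsection{Eisenstein coordinates}

For $u\in\R^3$ let
\begin{displaymath}
s(u)=u_1+u_2+u_3,\qquad z(u)=u_1+\omega u_2+\omega^2u_3,\qquad m(u)=|z(u)|^2 .
\end{displaymath}
The map $u\mapsto(s,z)$ is a linear isomorphism from $\R^3$ to $\R\times\C$, and
\begin{equation}\label{eq_inverse}
3u_j=s+\omega^{1-j}z+\omega^{j-1}\overline z,\qquad 3(u_1^2+u_2^2+u_3^2)=s^2+2m .
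\end{equation}
The image of $\Z^3$ is
\begin{equation}\label{eq_image}
\{(s,z)\in\Z\times\Z[\omega]:z\equiv s\Mod{1-\omega}\}.
\end{equation}
Indeed, the congruence is clearly necessary. If it holds and $z=a+b\omega$, then $s=a+b+3c$ for some $c\in\Z$, and we can take $u=(a+c,b+c,c)$. A natural number $m$ is the norm of at most $6\tau(m)$ Eisenstein integers, so
\begin{equation}\label{eq_fibre}
\#\{u\in\Z^3:s(u)=s,\ m(u)=m\}\le6\tau(m)\qquad(m\ge1).
\end{equation}
For $m=0$ there is at most one such $u$.

Define
\begin{displaymath}
E(s)=\frac{3N_2-s^2-(N_1-s)^2}{2}=-s^2+N_1s+\frac{3N_2-N_1^2}{2}.
\end{displaymath}
This polynomial has integer coefficients, and $E(s)=E(N_1-s)\le2X^2$. By (\ref{eq_inverse}), a point $x=(u,v)\in\Z^3\times\Z^3$ solves (\ref{eq_system}) if and only if
\begin{equation}\label{eq_split}
s(u)+s(v)=N_1,\qquad m(u)+m(v)=E(s(u)).
\end{equation}
We write $\mathcal S$ for the set of all these integer solutions.

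For each prime $p\equiv1\pmod3$ fix $\pi_p\in\Z[\omega]$ with $|\pi_p|^2=p$ and $\pi_p\equiv1\pmod3$. This is possible because the six units represent the six invertible classes modulo $3$. If $H$ is a product of $k$ distinct such primes, let
\begin{displaymath}
\Gamma_H=\Big\{\prod_{p\mid H}\gamma_p:\gamma_p\in\{\pi_p,\overline{\pi_p}\}\Big\}.
\end{displaymath}
The $2^k$ elements of $\Gamma_H$ have norm $H$, are congruent to $1$ modulo $3$, and generate distinct ideals. For $\gamma\in\Gamma_H$ let $M_\gamma$ be the linear map of $\R^3$ given by
\begin{displaymath}
s(M_\gamma y)=s(y),\qquad z(M_\gamma y)=\gamma z(y).
\end{displaymath}

\begin{Lemma}\label{lemma_maps}
Let $\gamma\in\Gamma_H$.
\begin{enumerate}
\item The map $M_\gamma$ is a bijection from $\Z^3$ to $\{u\in\Z^3:\gamma\mid z(u)\}$, and $m(M_\gamma y)=Hm(y)$.
\item In the Euclidean norm, $|y|\le|M_\gamma y|\le H^{1/2}|y|$.
\item If $\gamma_1,\gamma_2\in\Gamma_H$ are distinct, then any three of the six linear forms $y\mapsto(M_{\gamma_i}y)_j$, with $i\in\{1,2\}$ and $j\in\{1,2,3\}$, are linearly independent.
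\end{enumerate}
\end{Lemma}

\begin{proof}
The first claim follows from (\ref{eq_image}) and $\gamma\equiv1\pmod{1-\omega}$. The second follows from (\ref{eq_inverse}). Also by (\ref{eq_inverse}), the six forms are $(s+cz+\overline{cz})/3$ with $c=\omega^{1-j}\gamma_i$. Three such forms are dependent exactly when the three points $c\in\C$ are collinear. Our six points are distinct, because $\gamma_1/\gamma_2$ is not a unit, and they lie on the circle $|c|^2=H$. Hence no three of them are collinear.
\end{proof}

\subsection{Auxiliary estimates}

We use the following case of Shiu's theorem \cite{shiu}. For fixed $j\ge1$, and for $Y\ge2$, $d\le Y^{1/2}$ and $(a,d)=1$,
\begin{equation}\label{eq_shiu}
\sum_{\substack{n\le Y\\ n\equiv a\Mod d}}\tau(n)^j\ll_j\frac{Y}{\phi(d)}(\log Y)^{2^j-1}.
\end{equation}
We also need a generalized von Neumann inequality as in \cite{green-tao}. We give the proof, since the dependence on the coefficients matters.

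\begin{Lemma}\label{lemma_neumann}
Let $1\le B\le X$. Let $\ell_1,\dots,\ell_6$ be linear forms in three variables with integer coefficients of absolute value at most $B$, any three of which are linearly independent. Let $f_1,\dots,f_6:[X]\to\C$ satisfy $|f_i|\le1$. Then, for each $j$,
\begin{displaymath}
\sum_{y\in\Z^3\cap[-2X,2X]^3}\ \prod_{i=1}^6f_i(\ell_i(y))\ll B^9X^3L^3\,\|f_j\|_{U^3[X]} .
\end{displaymath}
\end{Lemma}

\begin{proof}
Take a prime $P$ with $100B^3X<P\le200B^3X$, and regard the $f_i$ as functions on $\F_P$. The determinant of any three of the forms is non-zero and has absolute value at most $6B^3$, so any three forms remain independent modulo $P$. On the box we have $|\ell_i(y)|\le6BX$, so reduction modulo $P$ does not change the value $f_i(\ell_i(y))$.

Expand the characteristic function of the box in characters of $\F_P^3$. The coefficients have $\ell^1$-norm $O(L^3)$. Since $\ell_1,\ell_2,\ell_3$ form a basis, each character can be absorbed into $f_1,f_2,f_3$ as linear phases, and this does not change their $U^3$-norms. As $\|f_j\|_{U^3(\F_P)}\le\|f_j\|_{U^3[X]}$, it is enough to prove that
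\begin{equation}\label{eq_neumann}
\Big|\E_{y\in\F_P^3}\prod_{i=1}^6f_i(\ell_i(y))\Big|\le\|f_j\|_{U^3(\F_P)} .
\end{equation}
Divide the five forms other than $\ell_j$ into three classes with at most two forms in each. For $h\in\{1,2,3\}$ choose $v_h\in\F_P^3$ such that $\ell_j(v_h)=1$ and the forms of the $h$-th class vanish at $v_h$. Replace $y$ by $y+t_1v_1+t_2v_2+t_3v_3$ and average over $t\in\F_P^3$. For fixed $y$ the product is $f_j(\ell_j(y)+t_1+t_2+t_3)$ times three functions bounded by $1$, the $h$-th of which does not depend on $t_h$. Three applications of the Cauchy--Schwarz inequality remove these functions and give (\ref{eq_neumann}).
\end{proof}

\subsection{Transference lemma}

Let $k\ge1$. Let $H$ and $H'$ be coprime, and let each be a product of $k$ distinct primes congruent to $1$ modulo $3$. For $\gamma\in\Gamma_H$ and $\gamma'\in\Gamma_{H'}$ put
\begin{displaymath}
\mathcal S(\gamma,\gamma')=\{(u,v)\in\mathcal S:\ \gamma\mid z(u),\ \gamma'\mid z(v),\ (E(s(u)),HH')=1\}.
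\end{displaymath}
On this set $m(u)m(v)\ne0$. For example, $m(u)=0$ would give $H'\mid E(s(u))$ by (\ref{eq_split}). For $f:[X]\to\R$ define
\begin{equation}\label{eq_T}
T_{H,H'}(f)=\E_{\gamma\in\Gamma_H}\ \E_{\gamma'\in\Gamma_{H'}}\ \sum_{x\in\mathcal S(\gamma,\gamma')}f(x_1)\cdots f(x_6).
\end{equation}

\begin{Lemma}\label{lemma_transference}\textbf{(Transference lemma)}
Let $H,H'$ be as above, with $HH'\le X$. Let $f,g:[X]\to\R$ satisfy $|f|,|g|\le L$ and $\|f-g\|_{U^3[X]}\le\eta$. Then
\begin{displaymath}
T_{H,H'}(f)-T_{H,H'}(g)\ll\frac{X^3L^{10}}{2^{k/2}\phi(HH')}+\eta^{1/2}(HH')^4X^3L^{11}.
\end{displaymath}
\end{Lemma}

\begin{proof}
Put $V=X^3/\phi(HH')$. For a function $F$ supported on $[X]^3$ let
\begin{displaymath}
A_HF(y)=\E_{\gamma\in\Gamma_H}F(M_\gamma y)\qquad(y\in\Z^3).
\end{displaymath}
If $M_\gamma y\in[X]^3$ for some $\gamma\in\Gamma_H$, then
\begin{equation}\label{eq_support}
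1\le s(y)\le3X,\qquad Hm(y)\le2X^2,\qquad y\in[-2X,2X]^3 .
\end{equation}
Here we used Lemma \ref{lemma_maps} and the identity $2m(u)=\sum_{i<j}(u_i-u_j)^2$. For two such functions $F,F'$ define
\begin{displaymath}
\mathcal B(F,F')=\sum_{y,y'}A_HF(y)\,A_{H'}F'(y'),
\end{displaymath}
where the sum is over $y,y'\in\Z^3$ satisfying
\begin{equation}\label{eq_y}
s(y)+s(y')=N_1,\qquad Hm(y)+H'm(y')=E(s(y)),\qquad(E(s(y)),HH')=1 .
\end{equation}
By Lemma \ref{lemma_maps} and (\ref{eq_split}), for every $\gamma$ and $\gamma'$ the map $(y,y')\mapsto(M_\gamma y,M_{\gamma'}y')$ is a bijection from the solutions of (\ref{eq_y}) to $\mathcal S(\gamma,\gamma')$. Now take $F(u)=f(u_1)f(u_2)f(u_3)$, $G(u)=g(u_1)g(u_2)g(u_3)$ and $\Delta=F-G$. Then
\begin{displaymath}
T_{H,H'}(f)-T_{H,H'}(g)=\mathcal B(F,F)-\mathcal B(G,G)=\mathcal B(\Delta,F)+\mathcal B(G,\Delta).
\end{displaymath}
Since $E(s)=E(N_1-s)$, the last two terms can be treated in the same way, and we only consider $\mathcal B(\Delta,F)$.

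Let
\begin{displaymath}
\mathcal A=\{y\in\Z^3:Hm(y)\equiv E(s(y))\Mod{H'},\ (E(s(y)),HH')=1\}.
\end{displaymath}
This is a union of residue classes modulo $HH'$. Let $\rho(y)$ be the number of $y'$ satisfying (\ref{eq_y}), so that $\rho$ vanishes outside $\mathcal A$. As $|F|\le L^3$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_cauchy}
|\mathcal B(\Delta,F)|^2\le L^6\,\Sigma_1\Sigma_2,\qquad\Sigma_1=\sum_{1\le s(y)\le3X}\rho(y)^2,\qquad\Sigma_2=\sum_{y\in\mathcal A}|A_H\Delta(y)|^2 .
\end{equation}

We first bound $\Sigma_1$. Fix $s$ with $(E(s),HH')=1$, and let $m,m'\ge0$ satisfy $Hm+H'm'=E(s)$. Then $m$ lies in a fixed reduced class modulo $H'$ and $m'$ lies in a fixed reduced class modulo $H$. In particular both are positive. Moreover $m\le2X^2/H$ and $m'\le2X^2/H'$. The hypothesis $HH'\le X$ allows us to use (\ref{eq_shiu}) in these ranges. By (\ref{eq_fibre}) and the inequality $\tau(m)\tau(m')^2\le\tau(m)^3+\tau(m')^3$, we obtain
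\begin{equation}\label{eq_sigma1}
\Sigma_1\ll\sum_{\substack{1\le s\le3X\\(E(s),HH')=1}}\ \sum_{\substack{m,m'\ge1\\ Hm+H'm'=E(s)}}\big(\tau(m)^3+\tau(m')^3\big)\ll VL^7 .
\end{equation}

Next we expand the square in $\Sigma_2$, which gives
\begin{displaymath}
\Sigma_2=\E_{\gamma_1,\gamma_2\in\Gamma_H}\Sigma(\gamma_1,\gamma_2),\qquad\Sigma(\gamma_1,\gamma_2)=\sum_{y\in\mathcal A}\Delta(M_{\gamma_1}y)\Delta(M_{\gamma_2}y).
\end{displaymath}
By (\ref{eq_fibre}) and (\ref{eq_shiu}) with $j=1$, there are $O(VL)$ points $y\in\mathcal A$ satisfying (\ref{eq_support}). Hence $\Sigma(\gamma_1,\gamma_1)\ll VL^7$.

Suppose that $\gamma_1\ne\gamma_2$, and let $\ell_1,\dots,\ell_6$ be the forms in part 3 of Lemma \ref{lemma_maps}. Their coefficients are integers of absolute value at most $H^{1/2}$. With $h=f-g$ we have
\begin{displaymath}
\Delta(u)=h(u_1)f(u_2)f(u_3)+g(u_1)h(u_2)f(u_3)+g(u_1)g(u_2)h(u_3).
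\end{displaymath}
So $\Delta(M_{\gamma_1}y)\Delta(M_{\gamma_2}y)$ is a sum of nine products $\prod_if_i(\ell_i(y))$, in each of which all the $f_i$ are bounded by $2L$ and at least one equals $h$. The function $1_{\mathcal A}$ is a linear combination of $(HH')^3$ phases $e(\theta\cdot y)$, with coefficients of absolute value at most $1$. Each phase can be written as $\prod_{i\le3}e(\theta_i'\ell_i(y))$ with real $\theta_i'$, and absorbed into $f_1,f_2,f_3$. By (\ref{eq_support}) and Lemma \ref{lemma_neumann} with $B=H^{1/2}$, it follows that
\begin{displaymath}
\Sigma(\gamma_1,\gamma_2)\ll(HH')^3H^{9/2}X^3L^8\eta .
\end{displaymath}
The pairs with $\gamma_1=\gamma_2$ form a proportion $2^{-k}$ of all pairs. Therefore
\begin{equation}\label{eq_sigma2}
\Sigma_2\ll2^{-k}VL^7+\eta(HH')^8X^3L^8 .
\end{equation}
The lemma follows from (\ref{eq_cauchy}), (\ref{eq_sigma1}), (\ref{eq_sigma2}) and $V\le X^3$.
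\end{proof}

\section{Proof of the main theorem}\label{section_proof}

\subsection{Definitions}\label{section_definitions}

We use the Siegel model of Tao and Ter\"av\"ainen \cite[Section 2]{tao-teravainen}. Let
\begin{displaymath}
Q=\exp(L^{1/10}),\qquad P(Q)=\prod_{p<Q}p .
\end{displaymath}
Call a primitive real character $\chi$ of conductor $q\le Q$ exceptional if its $L$-function has a real zero $\beta\in(1-c_0/\log Q,1)$. Here $c_0>0$ is a small absolute constant, chosen as in \cite{tao-teravainen} so that there is at most one such pair $(\chi,\beta)$. For $n\in[X]$ put
\begin{equation}\label{eq_model}
\Lambda^\sharp(n)=\frac{P(Q)}{\phi(P(Q))}\,1_{(n,P(Q))=1}\,\big(1-n^{\beta-1}\chi(n)\big).
\end{equation}
If there is no exceptional character, we omit the last factor and set $q=1$. In both cases $0\le\Lambda^\sharp\le L$, by Mertens' theorem. We write $\Lambda$ for the von Mangoldt function restricted to $[X]$.

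If the exceptional character exists, let $p_0$ be the largest prime factor of $q$. Since Dirichlet $L$-functions do not vanish at $1$, the conductor $q$ tends to infinity with $X$. It is squarefree apart from a possible factor $4$ or $8$. So $p_0$ also tends to infinity, and it divides $q$ exactly once. If there is no exceptional character, all conditions below that involve $p_0$ or $\chi$ are to be ignored.

\subsection{Key lemmas}

The first lemma is a theorem of Leng \cite{leng}, in which $\Lambda^\sharp$ is denoted by $\Lambda_{\mathrm{Siegel}}$.

\begin{Lemma}\label{lemma_uniformity}\textbf{(Uniformity)}
There is an absolute constant $c_1\in(0,1/10]$ such that
\begin{displaymath}
\|\Lambda-\Lambda^\sharp\|_{U^3[X]}\ll\exp(-L^{c_1}).
\end{displaymath}
\end{Lemma}

We now choose the indices. Let
\begin{displaymath}
\kappa=c_1/2,\qquad k=\lceil40\log L\rceil .
\end{displaymath}
Consider the primes $p\ne p_0$ with $L<p\le\exp(L^\kappa)$. Let $\mathcal P$ consist of those with $p\equiv1\pmod{12}$, and let $\mathcal P'$ consist of those with $p\equiv7\pmod{12}$. Let $\mathcal H$ and $\mathcal H'$ be the sets of products of $k$ distinct primes from $\mathcal P$ and $\mathcal P'$ respectively. For $H\in\mathcal H$ and $H'\in\mathcal H'$ we then have $(H,H')=1$ and
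\begin{equation}\label{eq_H}
2^k\ge L^{26},\qquad HH'\le\exp(2kL^\kappa)\le Q,\qquad\sum_{p\mid HH'}\frac1p\le\frac{2k}{L}=o(1).
\end{equation}

\begin{Lemma}\label{lemma_model}\textbf{(Lower bound for the model)}
Uniformly for $H\in\mathcal H$ and $H'\in\mathcal H'$,
\begin{displaymath}
T_{H,H'}(\Lambda^\sharp)\gg\frac{X^3}{HH'L^2}.
\end{displaymath}
\end{Lemma}

Lemma \ref{lemma_model} is proved in Section \ref{section_model}.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main} assuming Lemma \ref{lemma_model}]
Let $H\in\mathcal H$ and $H'\in\mathcal H'$. By (\ref{eq_H}) we have $\phi(HH')\gg HH'$ and $\log(HH')=o(L^{c_1})$. Lemmas \ref{lemma_transference} and \ref{lemma_uniformity} therefore give
\begin{displaymath}
T_{H,H'}(\Lambda)-T_{H,H'}(\Lambda^\sharp)\ll\frac{X^3}{HH'L^3}.
\end{displaymath}
Together with Lemma \ref{lemma_model} this shows that
\begin{equation}\label{eq_T_lower}
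T_{H,H'}(\Lambda)\gg\frac{X^3}{HH'L^2}.
\end{equation}

We sum this over $H$ and $H'$. Mertens' theorem in arithmetic progressions gives $\sum_{p\in\mathcal P}1/p\ge(\kappa/5)\log L$. Choosing the prime factors of $H$ one at a time, we find that
\begin{displaymath}
\sum_{H\in\mathcal H}\frac1H\ge\frac1{k!}\Big(\sum_{p\in\mathcal P}\frac1p-\frac kL\Big)^k\ge\Big(\frac{\kappa\log L}{6k}\Big)^k\ge\Big(\frac{\kappa}{250}\Big)^k\ge L^{-C_1}
\end{displaymath}
for an absolute constant $C_1$. The same bound holds for $\mathcal H'$.

Let $\mathcal S^*$ be the set of $(u,v)\in\mathcal S$ whose coordinates are prime powers and which satisfy $m(u)m(v)\ne0$. A solution contributes to $T_{H,H'}(\Lambda)$ only if it lies in $\mathcal S^*$ and satisfies $H\mid m(u)$ and $H'\mid m(v)$. Its contribution is then at most $L^6$. Hence (\ref{eq_T_lower}) implies that
\begin{displaymath}
\sum_{(u,v)\in\mathcal S^*}\tau(m(u))\tau(m(v))\gg X^3L^{-2C_1-8}.
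\end{displaymath}
On the other hand, by (\ref{eq_fibre}) and (\ref{eq_split}),
\begin{displaymath}
\sum_{(u,v)\in\mathcal S^*}\tau(m(u))^2\tau(m(v))^2\ll\sum_{1\le s\le X}\ \sum_{\substack{m,m'\ge1\\m+m'=E(s)}}\tau(m)^3\tau(m')^3\le X\sum_{m\le2X^2}\tau(m)^6\ll X^3L^{63}.
\end{displaymath}
The Cauchy--Schwarz inequality now gives $\#\mathcal S^*\gg X^3L^{-4C_1-79}$.

It remains to discard the solutions in which a coordinate is a proper prime power or two coordinates are equal. After a permutation, the offending coordinates belong to $u$. There are $O(X^{5/2})$ such triples $u\in[X]^3$. By (\ref{eq_fibre}) and (\ref{eq_split}), each of them extends to $O(X^\epsilon)$ solutions. This is negligible, and the theorem follows with $C=4C_1+80$.
\end{proof}

\section{Solutions in residue classes}\label{section_classes}

From now on we eliminate the last variable. For $x\in\Z^5$ we put $x_6=N_1-x_1-\dots-x_5$ and
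\begin{displaymath}
\Phi(x)=x_1^2+\dots+x_6^2-N_2,
\end{displaymath}
and we identify $\mathcal S$ with the set of zeros of $\Phi$. The quadratic part of $\Phi$ is $x^{T}Ax$, where $A$ has entries $2$ on the diagonal and $1$ elsewhere. Thus $\det A=6$.

Similarly, for $t\in\R^5$ we put $t_6=1-t_1-\dots-t_5$ and $\Psi(t)=t_1^2+\dots+t_6^2$. Then $\Phi(Xt)=X^2(\Psi(t)-\nu)$ with $\nu=N_2/N_1^2$. Fix a smooth function $w:\R^5\to[0,1]$, depending only on $\delta$, which is compactly supported in the region $t_1,\dots,t_6>0$ and equals $1$ when $t_1,\dots,t_6\ge\delta/20$.

Let $\Omega\subseteq\Z^5$ be a union of residue classes modulo $D$. For $(a,r)=1$ and $c\in\Z^5$ put
\begin{displaymath}
G_\Omega(a,r;c)=\E_{x\bmod rD}1_\Omega(x)\,e\Big(\frac{a\Phi(x)}r+\frac{c\cdot x}{rD}\Big).
\end{displaymath}
On a class $x=x_0+Dy$ the phase is $(aD^2y^TAy+b\cdot y)/r$ plus a constant, where $b\in\Z^5$. By differencing, the squared absolute value of the average over $y$ modulo $r$ is at most
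\begin{displaymath}
r^{-5}\#\{h\bmod r:2aD^2Ah\equiv0\Mod r\}\le(12D^2)^5r^{-5}.
\end{displaymath}
Hence
\begin{equation}\label{eq_gauss}
G_\Omega(a,r;c)\ll D^5r^{-5/2}.
\end{equation}
It follows that the singular series
\begin{displaymath}
\mu(\Omega)=\sum_{r\ge1}\ \sideset{}{^*}\sum_{a\bmod r}G_\Omega(a,r;0)
\end{displaymath}
converges absolutely. It does not depend on the choice of $D$, and it is finitely additive in $\Omega$.

If $\Omega_p$ is a union of classes modulo a power of $p$, define
\begin{displaymath}
\mu_p(\Omega_p)=\sum_{j\ge0}\ \sideset{}{^*}\sum_{a\bmod p^j}G_{\Omega_p}(a,p^j;0)=\lim_{j\to\infty}p^{-4j}\#\{x\bmod p^j:x\in\Omega_p,\ p^j\mid\Phi(x)\}.
\end{displaymath}
This is non-negative and finitely additive. By the Chinese remainder theorem and (\ref{eq_gauss}),
\begin{equation}\label{eq_euler}
\mu\Big(\bigcap_p\Omega_p\Big)=\prod_p\mu_p(\Omega_p),\qquad\mu_p(\Z^5)=1+O(p^{-3/2}),
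\end{equation}
provided that $\Omega_p=\Z^5$ for all but finitely many $p$.

The next lemma is the classical circle method for a quadratic polynomial in five variables, with some uniformity in the modulus.

\begin{Lemma}\label{lemma_classes}
There is a number $J\gg1$, depending only on $\nu$ and $w$, with the following property. If $\Omega$ is a union of residue classes modulo $D\le\exp(L^{1/2})$, then
\begin{displaymath}
\sum_{\substack{x\in\Omega\\ \Phi(x)=0}}w(x/X)=J\mu(\Omega)X^3+O(X^{29/10}).
\end{displaymath}
\end{Lemma}

\begin{proof}
The sum equals $\int_0^1S(\alpha)\,d\alpha$, where $S(\alpha)=\sum_{x\in\Omega}w(x/X)e(\alpha\Phi(x))$. Poisson summation gives
\begin{equation}\label{eq_poisson}
S\Big(\frac ar+\frac{\lambda}{X^2}\Big)=X^5\sum_{c\in\Z^5}G_\Omega(a,r;c)\,I\Big(\lambda,\frac{Xc}{rD}\Big),
\end{equation}
where
\begin{displaymath}
I(\lambda,\xi)=\int_{\R^5}w(t)\,e\big(\lambda(\Psi(t)-\nu)-\xi\cdot t\big)\,dt .
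\end{displaymath}
The Fourier transform of $e(\lambda t^TAt)$ has constant absolute value $\asymp|\lambda|^{-5/2}$, and $\widehat w$ is integrable. Therefore
\begin{equation}\label{eq_I}
I(\lambda,\xi)\ll(1+|\lambda|)^{-5/2}
\end{equation}
uniformly in $\xi$. If $|\xi|\ge X^\epsilon(1+|\lambda|)$, then integration by parts gives $I(\lambda,\xi)\ll_j|\xi|^{-j}$ for every $j$.

By Dirichlet's theorem, every $\alpha$ has the form $a/r+\lambda/X^2$ with $(a,r)=1$, $r\le X$ and $|\lambda|\le X/r$. In this range the terms of (\ref{eq_poisson}) with $|c|>2DX^\epsilon$ contribute $O(1)$. Since $D\ll X^\epsilon$, it follows from (\ref{eq_gauss}) and (\ref{eq_I}) that
\begin{equation}\label{eq_S}
S(\alpha)\ll X^{5+\epsilon}r^{-5/2}(1+|\lambda|)^{-5/2}.
\end{equation}
Let the major arcs be the disjoint arcs given by $r\le X^{1/4}$ and $|\lambda|\le X^{1/4}$. By (\ref{eq_S}), the rest of the circle contributes
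\begin{displaymath}
\ll X^{3+\epsilon}\Big(\sum_{r>X^{1/4}}r^{-3/2}+\int_{X^{1/4}}^\infty\lambda^{-5/2}d\lambda\Big)\ll X^{23/8+\epsilon}.
\end{displaymath}
On the major arcs $X/(rD)\ge X^{1/2}$, so the terms of (\ref{eq_poisson}) with $c\ne0$ contribute $O(1)$. In the term $c=0$ we extend the sum over $r$ and the integral over $\lambda$ to infinity. By (\ref{eq_gauss}) and (\ref{eq_I}) this again costs $O(X^{23/8+\epsilon})$. We obtain the stated formula with $J=\int_\R I(\lambda,0)\,d\lambda$.

By Fourier inversion, $J$ is the density at $\nu$ of the image of the measure $w(t)\,dt$ under $\Psi$, and it is continuous in $\nu$. For $\nu>1/6$, the level set $\Psi=\nu$ is a sphere of positive radius in the hyperplane $t_1+\dots+t_6=1$, and $J$ is a positive multiple of the integral of $w$ over this sphere. At the point $(1-5y,y,y,y,y,y)$ we have $\Psi=1-10y+30y^2$. As $y$ runs over $[\delta/10,1/6]$, this takes every value in $[1/6+\delta,1-\delta]$, and $w=1$ near each of these points. So $J$ is positive on this compact interval of values of $\nu$, and $J\gg1$ follows from (\ref{eq_real}).
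\end{proof}

\section{Local densities}\label{section_local}

We have $\partial\Phi/\partial x_i=2(x_i-x_6)$. Hence, for odd $p$, a solution of (\ref{eq_system}) modulo $p$ is non-singular unless all six coordinates are equal. By Hensel's lemma the residue class of a non-singular solution has $\mu_p$-measure $p^{-4}$. Let
\begin{displaymath}
U_p=\{x\in\Z^5:p\nmid x_1\cdots x_6\}.
\end{displaymath}

\begin{Lemma}\label{lemma_units}
Uniformly in $p$, $N_1$ and $N_2$ we have $\mu_p(U_p)\gg1$ and $\mu_p(U_p)\ge1-7/p+O(p^{-3/2})$. Moreover, if $p$ exceeds an absolute constant and $\epsilon_1,\dots,\epsilon_6\in\{\pm1\}$, then
\begin{equation}\label{eq_signs}
\mu_p\Big(\Big\{x:\Big(\frac{x_i}p\Big)=\epsilon_i\text{ for }1\le i\le6\Big\}\Big)\ge2^{-7}.
\end{equation}
\end{Lemma}

\begin{proof}
We consider three cases.

\textbf{Case (i)} $p=2$. Take $x_4=1$, and choose $x_5\in\{1,3\}$ so that $N_1-3-x_5=2a$ with $a$ even. Let $(x_2,x_3)$ be $(1,1)$ or $(-1,3)$. By (\ref{eq_congruence}) the number
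\begin{displaymath}
N_2-x_2^2-x_3^2-x_4^2-x_5^2-2a^2
\end{displaymath}
is congruent to $2$ modulo $8$, and its values for the two choices differ by $8$. For one choice it is congruent to $2$ modulo $16$, so it equals $2b^2$ for a $2$-adic unit $b$. With $x_1=a+b$ and $x_6=a-b$ we get a solution of (\ref{eq_system}) in $2$-adic units, at which $\partial\Phi/\partial x_1=4b$. By Hensel's lemma, an odd root $x_1$ persists when $x_2,\dots,x_5$ are changed by multiples of $32$. Thus $\mu_2(U_2)\ge2^{-20}$.

\textbf{Case (ii)} $p\in\{3,5\}$. Modulo $3$, take $j$ coordinates equal to $1$ and the others equal to $-1$, where $j\in\{1,2,3\}$ satisfies $2j\equiv N_1$. The quadratic congruence holds because $3\mid N_2$. Modulo $5$, choose $j\in\{1,\dots,5\}$ with $6-2j\equiv N_2$, and take $j$ coordinates equal to $\pm2$ and the others equal to $\pm1$. By the Cauchy--Davenport theorem the signs can be chosen so that the sum is $N_1$. Both solutions are non-singular, so $\mu_p(U_p)\ge p^{-4}$.

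\textbf{Case (iii)} $p\ge7$. Let $n_p$ be the number of solutions of (\ref{eq_system}) in $(\F_p^*)^6$, and let
\begin{displaymath}
K(a,b)=\sum_{x\in\F_p^*}e\Big(\frac{ax+bx^2}p\Big).
\end{displaymath}
For $(a,b)\ne(0,0)$ we have $|K(a,b)|\le\sqrt p+1$. A pair of residues is determined up to order by its sum and its sum of squares, so $\sum_{a,b}|K(a,b)|^4\le2p^2(p-1)^2$. By orthogonality,
\begin{displaymath}
p^2n_p\ge(p-1)^6-(\sqrt p+1)^2\big(2p^2(p-1)^2-(p-1)^4\big)=(p-1)^6(1-\theta_p),
\end{displaymath}
where
\begin{displaymath}
\theta_p=\frac{2p^2(p-1)^{-2}-1}{(\sqrt p-1)^2}=\frac1p+O(p^{-3/2}).
\end{displaymath}
The numbers $\theta_p$ decrease and $\theta_7<2/3$, so $n_p\ge2$. At most one solution has all its coordinates equal. Hence $\mu_p(U_p)\ge(n_p-1)p^{-4}$, which is at least $p^{-4}$ and at least $1-7/p+O(p^{-3/2})$. Together with the previous cases this proves the first two claims.

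For (\ref{eq_signs}) we restrict the sum $K(a,b)$ to the quadratic residues or to the non-residues. By Weil's bound the restricted sums are $O(\sqrt p)$ when $(a,b)\ne(0,0)$. So there are $2^{-6}p^4+O(p^3)$ solutions with the prescribed Legendre symbols, and at most one of them is singular.
\end{proof}

It follows from Lemma \ref{lemma_units} and Mertens' theorem that
\begin{equation}\label{eq_product}
\prod_{p\in\mathcal R}\mu_p(U_p)\gg(\log Q)^{-7}\ge L^{-1}
\end{equation}
for every set $\mathcal R$ of primes not exceeding $Q$.

Next we treat the primes dividing the indices. As before, $u=(x_1,x_2,x_3)$ and $v=(x_4,x_5,x_6)$.

\begin{Lemma}\label{lemma_index}
Let $p\equiv1\pmod3$ with $p\ge13$, and let $\pi\in\Z[\omega]$ have norm $p$. Then
\begin{displaymath}
\mu_p\big(\{x\in U_p:\pi\mid z(u),\ p\nmid E(s(u))\}\big)\ge\frac1p\Big(1-\frac{12}p\Big).
\end{displaymath}
The same holds with $z(v)$ in place of $z(u)$.
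\end{Lemma}

\begin{proof}
Identify $\Z[\omega]/(\pi)$ with $\F_p$, and let $\zeta$, $z_1$, $z_2$ be the images of $\omega$, $z(u)$, $\overline{z(u)}$. By (\ref{eq_inverse}), the residues $s=s(u)$, $z_1$, $z_2$ are linear coordinates on $\F_p^3$, with
\begin{displaymath}
3u_j=s+\zeta^{1-j}z_1+\zeta^{j-1}z_2,\qquad m(u)=z_1z_2 .
\end{displaymath}
Define $s',z_1',z_2'$ in the same way from $v$. We count solutions of (\ref{eq_split}) in $\F_p$ with $z_1=0$.

There are at least $p-2$ values of $s$ with $E(s)\ne0$. For each of them there are at least $p-3$ values of $z_2$ with $u_1u_2u_3\ne0$. The second triple must satisfy $s'=N_1-s$ and $z_1'z_2'=E(s)$, so it is determined by $z_1'\in\F_p^*$. Each equation $v_j=0$ is a non-trivial quadratic equation in $z_1'$. This leaves at least $p-7$ choices with $v_1v_2v_3\ne0$. All these solutions are non-singular, since $z_1'\ne0$. The measure is therefore at least
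\begin{displaymath}
\frac{(p-2)(p-3)(p-7)}{p^4}\ge\frac1p\Big(1-\frac{12}p\Big).
\end{displaymath}
The last claim follows by exchanging the two triples.
\end{proof}

\section{Lower bound for the model}\label{section_model}

We use the fundamental lemma of the sieve in the following form (see \cite[Fundamental Lemma 6.3]{iwaniec}). Let $P$ be a divisor of $P(Q)$, and let $g$ be a multiplicative function on the divisors of $P$. Suppose that $0\le g(p)<1$ and
\begin{equation}\label{eq_dimension}
\prod_{\substack{y_1\le p<y_2\\p\mid P}}(1-g(p))^{-1}\le C_2\Big(\frac{\log y_2}{\log y_1}\Big)^7\qquad(2\le y_1<y_2).
\end{equation}
Then there are $C_3$, depending only on $C_2$, and real numbers $\lambda_d$ with $|\lambda_d|\le1$, supported on the divisors $d\le Q^{C_3}$ of $P$, such that
\begin{equation}\label{eq_sieve}
\sum_{d\mid n}\lambda_d\le1_{(n,P)=1}\quad(n\ge1),\qquad\sum_d\lambda_dg(d)\ge\frac12\prod_{p\mid P}(1-g(p)).
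\end{equation}

\begin{proof}[Proof of Lemma \ref{lemma_model}]
Fix $\gamma\in\Gamma_H$ and $\gamma'\in\Gamma_{H'}$, and put $W=qHH'$. By (\ref{eq_H}) we have $W\le Q^2$. Let $\Omega$ be the set of $x\in\Z^5$ satisfying
\begin{equation}\label{eq_Omega1}
\gamma\mid z(u),\qquad\gamma'\mid z(v),\qquad(E(s(u)),HH')=1,\qquad(x_1\cdots x_6,W)=1
\end{equation}
and
\begin{equation}\label{eq_Omega2}
\chi(x_1)=\dots=\chi(x_6)=-1 .
\end{equation}
This is a union of residue classes modulo $W$. Let $P$ be the product of the primes $p<Q$ that do not divide $W$, and put
\begin{displaymath}
Z=\sum_{\substack{x\in\Omega,\ \Phi(x)=0\\(x_1\cdots x_6,P)=1}}w(x/X).
\end{displaymath}
Every point that contributes to $Z$ lies in $\mathcal S(\gamma,\gamma')\cap[X]^6$. By (\ref{eq_model}) it satisfies $\Lambda^\sharp(x_i)\ge1$ for all $i$. Since $\Lambda^\sharp\ge0$ and $w\le1$, it is enough by (\ref{eq_T}) to show that
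\begin{equation}\label{eq_goal}
Z\gg\frac{X^3}{HH'L^2}.
\end{equation}

We first estimate $\mu(\Omega)$. The conditions (\ref{eq_Omega1}) are a conjunction of conditions modulo the individual primes dividing $W$. To deal with (\ref{eq_Omega2}), write $\chi$ as the product of the Legendre symbol modulo $p_0$ and a real character modulo $q/p_0$. Recall that $p_0\nmid HH'$, so that $p_0$ is coprime to $W/p_0$. Fix a class modulo $W/p_0$ which satisfies the conditions (\ref{eq_Omega1}) at the primes other than $p_0$. On this class, (\ref{eq_Omega2}) just prescribes the six Legendre symbols modulo $p_0$. By (\ref{eq_signs}) this condition has $\mu_{p_0}$-measure at least $2^{-7}$, whichever class was fixed.

We sum over these classes and use (\ref{eq_euler}) and Lemma \ref{lemma_index}. This gives
\begin{displaymath}
\mu(\Omega)\ge2^{-7}\prod_{p\mid HH'}\frac1p\Big(1-\frac{12}p\Big)\prod_{\substack{p\mid q,\ p\ne p_0\\p\nmid HH'}}\mu_p(U_p)\prod_{p\nmid W}\mu_p(\Z^5).
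\end{displaymath}
The first product is $\gg1/(HH')$ by (\ref{eq_H}), and the second is $\gg1/L$ by (\ref{eq_product}). The third is $\gg1$ by (\ref{eq_euler}) and the bound $\mu_p(\Z^5)\ge\mu_p(U_p)\gg1$. Hence
\begin{equation}\label{eq_mu}
\mu(\Omega)\gg\frac1{HH'L}.
\end{equation}

For $d\mid P$ let $\Omega(d)=\{x\in\Omega:d\mid x_1\cdots x_6\}$. Splitting $\Omega$ into classes modulo $W$ and using (\ref{eq_euler}), we see that
\begin{displaymath}
\mu(\Omega(d))=g(d)\mu(\Omega),\qquad g(d)=\prod_{p\mid d}\Big(1-\frac{\mu_p(U_p)}{\mu_p(\Z^5)}\Big).
\end{displaymath}
By Lemma \ref{lemma_units} and (\ref{eq_euler}) we have $1-g(p)\gg1$ and $0\le g(p)\le7/p+O(p^{-3/2})$. So (\ref{eq_dimension}) holds with an absolute constant $C_2$, and in particular $\prod_{p\mid P}(1-g(p))\gg1/L$.

For $d\le Q^{C_3}$, the set $\Omega(d)$ is a union of classes modulo $Wd\le Q^{C_3+2}\le\exp(L^{1/2})$, so Lemma \ref{lemma_classes} applies to it. From (\ref{eq_sieve}) we obtain
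\begin{displaymath}
Z\ge\sum_d\lambda_d\sum_{\substack{x\in\Omega(d)\\\Phi(x)=0}}w(x/X)\ge\frac12J\mu(\Omega)X^3\prod_{p\mid P}(1-g(p))-O\big(Q^{C_3}X^{29/10}\big).
\end{displaymath}
By (\ref{eq_mu}) the main term is $\gg X^3/(HH'L^2)$. The error term is negligible, because $HH'\le Q\ll X^\epsilon$. This proves (\ref{eq_goal}).
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{DLLSZ26}

\bibitem[Ark84]{arkhipov}
G. I. Arkhipov. On the Hilbert--Kamke problem. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 48 (1984), 3--52.

\bibitem[DLLSZ26]{ding}
Y. Ding, H. Li, Z. Liu, Y.-C. Sun and L. Zhao. Sums of eight cubes of primes. Preprint, arXiv:2612.20713.

\bibitem[Gre05]{green}
B. Green. Roth's theorem in the primes. \emph{Ann. of Math.} 161 (2005), 1609--1636.

\bibitem[Gre21]{green8}
B. Green. Quadratic forms in 8 prime variables. arXiv:2108.10401.

\bibitem[GT10]{green-tao}
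B. Green and T. Tao. Linear equations in primes. \emph{Ann. of Math.} 171 (2010), 1753--1850.

\bibitem[Hua65]{hua}
L. K. Hua. \emph{Additive Theory of Prime Numbers}. American Mathematical Society, 1965.

\bibitem[IK04]{iwaniec}
H. Iwaniec and E. Kowalski. \emph{Analytic Number Theory}. American Mathematical Society, 2004.

\bibitem[Klo42]{kloosterman}
H. D. Kloosterman. Simultane Darstellung zweier ganzen Zahlen als einer Summe von ganzen Zahlen und deren Quadratsumme. \emph{Math. Ann.} 118 (1942), 319--364.

\bibitem[Len22]{leng}
J. Leng. Improved quadratic Gowers uniformity for the M\"obius function. arXiv:2212.09635.

\bibitem[Mar40]{mardzhanishvili}
K. K. Mardzhanishvili. Sur un probl\`eme additif de la th\'eorie des nombres. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 4 (1940), 193--214.

\bibitem[Shi80]{shiu}
P. Shiu. A Brun--Titchmarsh theorem for multiplicative functions. \emph{J. Reine Angew. Math.} 313 (1980), 161--170.

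\bibitem[TT21]{tao-teravainen}
T. Tao and J. Ter\"av\"ainen. Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions. arXiv:2107.02158.

\bibitem[Woo22]{wooley}
T. D. Wooley. Subconvexity and the Hilbert--Kamke problem. arXiv:2201.02699.

\bibitem[Zha16]{zhao}
L. Zhao. The quadratic form in nine prime variables. \emph{Nagoya Math. J.} 223 (2016), 21--65.

\end{thebibliography}

\end{document}
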